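\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\inj}{inj}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hs}{\mathbb{H}^3}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainagain}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Non-amenable covers and finitely generated Kleinian groups}
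\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma<\PSL_2(\C)$ be a torsion-free finitely generated Kleinian group which is geometrically infinite. We show that $\Gamma$ has a normal subgroup of critical exponent $2$ whose quotient contains a non-abelian free group. Hence Brooks' amenability criterion for the critical exponents of normal subgroups holds for a non-elementary, torsion-free, finitely generated Kleinian group exactly when the group is geometrically finite. The proof extracts convex cocompact subgroups from geometric limits along a degenerate end and makes them finite by infinitely many Dehn fillings. It relies on tameness, on Mj's Cannon--Thurston maps, and on the work of Wise and Agol--Groves--Manning.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma<\PSL_2(\C)$ be a non-elementary Kleinian group. Throughout, Kleinian groups are torsion-free. Fix $o\in\Hs$ and let
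\[
\delta(\Gamma)=\limsup_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma: d(o,\gamma o)\le R\}
\]
be the critical exponent. Our concern is with normal subgroups which grow as fast as $\Gamma$ itself. We say that $\Gamma$ satisfies \emph{Brooks' criterion} if for every $N\lhd\Gamma$
\[
\delta(N)=\delta(\Gamma)\quad\Longleftrightarrow\quad \Gamma/N\text{ is amenable}.
\]

This geometric form of Kesten's theorem \cite{Kesten} was proved by Brooks for cocompact groups \cite{Brooks81}, and then for convex cocompact groups with $\delta(\Gamma)>1$ \cite{Brooks85}. Roblin \cite{Roblin} showed that amenability of the quotient always gives equality. The other implication was extended by Stadlbauer \cite{Stadlbauer}, Dougall and Sharp \cite{DS}, and Coulon, Dal'Bo and Sambusetti \cite{CDS}. Coulon, Dougall, Schapira and Tapie \cite{CDST} proved it for all strongly positively recurrent groups, a class containing the geometrically finite Kleinian groups. On the spectral side, Polymerakis \cite{Polymerakis} treats every manifold whose bottom of the spectrum lies below the essential spectrum.

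All of these converses require a gap at infinity. A finitely generated geometrically infinite group has no such gap, since by tameness and a theorem of Canary \cite{Canary92} the essential spectrum of $\Gamma\backslash\Hs$ begins at $0$. For some of these groups the criterion fails for a trivial reason: if $\Gamma=\Gamma_0*F_2$ with $\Gamma_0$ geometrically infinite, one takes the normal closure of $\Gamma_0$. Nothing of this kind is available when each degenerate end carries the whole group. For the fiber group of a closed fibered hyperbolic $3$-manifold, the criterion does hold whenever $\Gamma/N$ is linear or word hyperbolic (Remark~\ref{uniform}).

Which finitely generated Kleinian groups, then, satisfy Brooks' criterion? To our knowledge this has been open even for fiber groups. In this paper we give the complete answer.

\subsection{Statement of the main theorem}

\begin{thm}\label{main}
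Let $\Gamma$ be a finitely generated geometrically infinite Kleinian group, and let $F<\Gamma$ be any non-elementary convex cocompact subgroup. Then there is a normal subgroup $N\lhd\Gamma$ with $\delta(N)=2$ and $N\cap F=\{1\}$.
\end{thm}

Taking $F$ to be a Schottky group, we obtain a regular cover of $\Gamma\backslash\Hs$ which has $0$ in its spectrum, although its deck group contains a non-abelian free group. Together with \cite{CDST} this gives:

\begin{cor}\label{iff}
A non-elementary finitely generated Kleinian group satisfies Brooks' criterion if and only if it is geometrically finite.
\end{cor}

For fiber groups there is a purely algebraic consequence.

\begin{cor}\label{fiber}
Let $\Delta=\Gamma\rtimes\langle t\rangle$ be the fundamental group of a closed fibered hyperbolic $3$-manifold, and let $S$ be a finite symmetric generating set of the fiber group $\Gamma$. There is a subgroup $N\lhd\Gamma$ which is co-amenable in $\Delta$, while $\Gamma/N$ contains a non-abelian free group. The spectral radii of $\Gamma/N$ with respect to the generating sets $t^{-n}St^n$, $n\in\Z$, have supremum $1$.
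\end{cor}

\begin{rem}\label{uniform}
The proof shows that the last assertion holds for every $N\lhd\Gamma$ with $\delta(N)=2$. A non-amenable group with this property is neither linear \cite{BG} nor word hyperbolic \cite{ABLRSV}. Non-amenable groups which are not uniformly non-amenable were constructed by Osin \cite{Osin02}, in part as limits of hyperbolic groups, and our quotients are also such limits. Monod and Popa \cite{MP} showed, using other groups, that co-amenability need not pass to an intermediate subgroup.
\end{rem}

\subsection{Subgroups with disjoint cores}
Put $M=\Gamma\backslash\Hs$. For a non-elementary convex cocompact subgroup $H<\Gamma$, let $C(H)\subset M$ be the projection of the convex hull of the limit set of $H$. This set is compact and connected. Theorem~\ref{main} follows from two statements. The first locates large subgroups far out in a degenerate end.

\begin{thm}\label{far}
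Let $\Gamma$ be finitely generated and geometrically infinite. For every $\epsilon>0$ and every compact $K\subset M$, there is a non-elementary convex cocompact subgroup $H<\Gamma$ with $\delta(H)>2-\epsilon$ and $C(H)\cap K=\emptyset$.
\end{thm}

The second says that subgroups lying in different parts of $M$ can be treated independently in a quotient.

\begin{thm}\label{kill}
Let $\Gamma$ be a finitely generated Kleinian group and let $H_0,H_1,H_2,\dots$ be non-elementary convex cocompact subgroups. Suppose that the sets $C(H_j)$ are at pairwise distance at least $1$, and that they all avoid one fixed neighborhood of the rank two cusps of $M$. Then there is $N\lhd\Gamma$ such that $N\cap H_0=\{1\}$ and $N\cap H_j$ has finite index in $H_j$ for every $j\ge1$.
\end{thm}

The subgroups $H_j$ are not assumed to be malnormal, so each is made finite in several steps, by the induction on height of Agol, Groves and Manning \cite{AGM,Agol13}. The difficulty is to keep the infinitely many remaining subgroups intact at each step. We do this by keeping track of one set of words which contains the geodesics of all of them.

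\subsection{Structure of the paper}
In \S\ref{ends} we recall what is needed about degenerate ends and prove Theorem~\ref{far}. In \S\ref{filling} we review Dehn filling and Cannon--Thurston maps and prove Theorem~\ref{kill}. The main theorem and its corollaries are deduced in \S\ref{proofs}.

\section{Geometric limits along a degenerate end}\label{ends}

We use the Elstrodt--Patterson--Sullivan formula \cite{Sullivan87}: for any Kleinian group $\Lambda$, the bottom of the spectrum of $\Lambda\backslash\Hs$ is
\begin{equation}\label{EPS}
\lambda_0=\begin{cases}\delta(\Lambda)(2-\delta(\Lambda))&\text{if }\delta(\Lambda)\ge1,\\ 1&\text{if }\delta(\Lambda)\le 1.\end{cases}
\end{equation}
In this section $\Gamma$ is finitely generated and geometrically infinite. We write $M^0$ for the complement in $M$ of disjoint standard open neighborhoods of the cusps.

\subsection{Tameness and straight surfaces}
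Let $\Sigma$ be a closed oriented surface with a finite, possibly empty, set of punctures. Let $\phi:\pi_1\Sigma\to\Gamma$ be a homomorphism sending loops around punctures to parabolic elements. Choose a triangulation whose vertices are the punctures and one further point $v$. In the universal cover, map the lifts of $v$ into $\Hs$ equivariantly, and map each lifted puncture to the corresponding parabolic fixed point. Replace each triangle by the oriented, possibly degenerate, geodesic triangle with the resulting vertices.

The projection to $M$ is a $2$-cycle, which we call a \emph{straight surface} for $\phi$. It meets $M^0$ in a compact set. The number $q$ of its triangles depends only on $\Sigma$, and its area is at most $\pi q$.

The Tameness Theorem \cite{Agol04,CG} and the work of Bonahon \cite{Bonahon} and Canary \cite{Canary93,Canary96} give the following. The surfaces $f_n$ are Canary's useful simplicial hyperbolic surfaces.

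\begin{thm}\label{tame}
The manifold $M^0$ has an end with a neighborhood $\Sigma^0\times[0,\infty)$, where $\Sigma^0$ is a compact surface with interior $\Sigma$, such that every $U_s=\Sigma^0\times[s,\infty)$ has infinite volume and the following holds. There are a proper ray $\rho:[0,\infty)\to M^0$ exiting this end and straight surfaces $f_n$, for the homomorphism $\pi_1\Sigma\to\Gamma$ induced by inclusion, which leave every compact subset of $M$ and have algebraic intersection number one with $\rho$.
\end{thm}

\subsection{Sets of bounded volume and small perimeter}
The regions between the surfaces $f_n$ have bounded perimeter and large volume, which is how one proves that $\lambda_0(M)=0$ \cite{Canary92}. To pass to a geometric limit we also need an \emph{upper} bound on the volume. We obtain it by adding a few tetrahedra at a time, a device familiar from volume estimates such as \cite{Brock}.

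For $u\in L^1(M)$, write $\|Du\|$ for its total variation, and put $\per(E)=\|D1_E\|$.

\begin{lemma}\label{sets}
There is $A>0$ such that for every $L>0$ and every compact $K\subset M$ there is a measurable set $E\subset M\smallsetminus K$ with
\[
L\le\vol(E)\le L+A,\qquad \per(E)\le A .
\]
\end{lemma}

\begin{proof}
We may assume that $K$ is connected and contains $\rho(0)$. Fix $n$ with $f_n$ disjoint from $K$, then $s$ with $U_s$ disjoint from $f_n$, and then $\tau$ with $\rho([\tau,\infty))\subset U_s$. Let $W\subset U_s$ be a compact connected set which contains $\rho(\tau)$ and has volume greater than $L$. Finally fix $m$ with $f_m$ disjoint from $K\cup W\cup\rho([0,\tau])$.

Any two triangulations with the same vertex set are related, up to isotopy, by flips \cite{Hatcher}. Hence there are straight surfaces $f_n=g_0,g_1,\dots,g_r=f_m$, each obtained from the previous one by a flip or by changing the image of the vertex $v$. In the first case $g_i-g_{i-1}$ bounds one geodesic tetrahedron. In the second case, join the old and new positions of each edge by two geodesic triangles. Each face then gives a $2$-cycle of eight triangles in $\Hs$, which we cone to one of its vertices. In both cases $g_i-g_{i-1}$ bounds a sum $c_i$ of at most $8q$ geodesic tetrahedra, each of volume less than $2$.

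Let $u_i:M\to\Z$ be the signed multiplicity function of $c_1+\dots+c_i$, with $u_0=0$. By Stokes' theorem,
\[
\|u_i-u_{i-1}\|_1\le16q,\qquad \|Du_i\|\le \operatorname{area}(g_i)+\operatorname{area}(g_0)\le2\pi q .
\]
Put $E_i=\{u_i\ne0\}$. Since $1_{E_i}=\min(|u_i|,1)$, we have $\per(E_i)\le2\pi q$ and $\vol(E_i\triangle E_{i-1})\le16q$.

The function $u_r$ is locally constant off $f_n\cup f_m$. Up to a fixed sign, its change along a path is the intersection number of the path with $f_m-f_n$. It is constant on $U_{s'}$ for large $s'$, and being integrable it vanishes there. Following $\rho$ back to $\rho(\tau)$ shows that $|u_r|=1$ on $W$. Following $\rho$ back to $\rho(0)$ shows that $u_r=0$ on $K$.

The sets $E_i\cap E_r$ therefore avoid $K$, up to null sets, and have perimeter at most $4\pi q$. Their volumes go from $0$ to more than $L$ in steps of size at most $16q$. One of them is as required, with $A=16q$.
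\end{proof}

\subsection{Localization in the thick part}
Fix $\mu\in(0,1)$ such that every component of $\{\inj<\mu\}$ is a Margulis tube or a cusp.

\begin{lemma}\label{local}
For every $\epsilon>0$ there are $R>0$, points $x_n\in M$ leaving every compact set with $\inj(x_n)\ge\mu/2$, and non-zero Lipschitz functions $h_n$ supported in $B(x_n,R)$, such that $\int|\nabla h_n|^2\le\epsilon\int h_n^2$.
\end{lemma}

\begin{proof}
Let $T$ be convolution with a smooth radial probability density supported in the unit ball of $\Hs$. It acts on functions on $M$ and preserves integrals. There is a universal $c>0$ with
\[
\|Tu-u\|_1\le\|Du\|,\qquad \|\nabla Tu\|_1\le c\|Du\|,\qquad\|\nabla Tu\|_\infty\le c\|u\|_\infty .
\]
The last bound is immediate. For the first two, write $Tu(x)-u(x)$ and $\nabla Tu(x)$ as integrals of $u(y)-u(x)$ against the kernel and its gradient. Then use that, by invariance of the Liouville measure, the average of $|u(y)-u(x)|$ over the sphere of radius $r$ about a lift of $x$ has integral over $M$ at most $r\|Du\|$.

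Let $L$ be large and let $E$ be given by Lemma~\ref{sets}. Put $\varphi=T1_E$ and $\psi=\max(2\varphi-1,0)$. Since $\varphi\ge3/4$ on all of $E$ outside a set of volume at most $4A$,
\begin{equation}\label{psi}
\int|\nabla\psi|^2\le4c^2A,\qquad \frac{L-4A}4\le\int\psi^2\le\int\varphi\le L+A .
\end{equation}

A definite part of this mass lies in $M'=\{\inj\ge\mu/2\}$. Indeed, let $\theta:M\to[0,1]$ be a $(2/\mu)$-Lipschitz function equal to $1$ off $M'$ and to $0$ on $\{\inj\ge\mu\}$. Each component of $\{\inj<\mu\}$ embeds in the quotient of $\Hs$ by an elementary group, for which $\lambda_0=1$ by \eqref{EPS}. Thus
\[
\int_{M\smallsetminus M'}\psi^2\le\int|\nabla(\theta\psi)|^2\le8c^2A+8\mu^{-2}\int_{M'}\psi^2 .
\]
With \eqref{psi}, this gives $\int_{M'}\psi^2\ge c'L$ for all large $L$, where $c'>0$ is independent of $L$ and $E$.

Each point of $M'\cap\{\psi>0\}$ is the center of an embedded ball of radius $\min(\mu/2,1/(4c))$ on which $\varphi\ge1/4$. By \eqref{psi}, the set $M'\cap\{\psi>0\}$ is covered by unit balls centered at points $y_1,\dots,y_k$ of this set, with $k$ bounded in terms of $L$. Put $D=\sqrt{L+A}$. Let $\chi:M\to[0,1]$ be a $(1/D)$-Lipschitz function which equals $1$ on these balls and vanishes outside $V=\bigcup_iB(y_i,D+1)$. Then
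\[
\int|\nabla(\chi\psi)|^2\le8c^2A+2,\qquad\int(\chi\psi)^2\ge c'L .
\]

Fix $L$ so large that the ratio of these bounds is at most $\epsilon$. The restriction of $\chi\psi$ to some component of $V$ is non-zero and has Rayleigh quotient at most $\epsilon$. This component contains some $y_i$, and its diameter is bounded in terms of $L$. Since $y_i$ is within distance $1$ of $E$, the lemma follows by letting $K$ exhaust $M$ in Lemma~\ref{sets}.
\end{proof}

\subsection{Convex cocompact subgroups}
A geometric limit of conjugates of $\Gamma$ may be infinitely generated and may have new cusps. The next lemma removes both difficulties. We use the following facts.

\begin{enumerate}
\item The critical exponent of a non-elementary Kleinian group is the supremum of those of its finitely generated subgroups \cite{Sullivan79}. It is unchanged on passing to a normal subgroup with amenable quotient \cite{Roblin}.
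\item A finitely generated Kleinian group virtually embeds in a right-angled Artin group, and a convex cocompact one is virtually compact special \cite{Agol13,Wise}; see also \cite{AFW}. Right-angled Artin groups are residually torsion-free nilpotent \cite{DK}.
\item Let $H<\Lambda$ be finitely generated Kleinian groups, with $H$ geometrically infinite. By tameness and the covering theorem \cite{Canary96}, either $\Lambda$ is a lattice and $H$ is a virtual fiber, or $H$ contains a conjugate of a finite index subgroup of the group carried by a degenerate end of the non-cuspidal part of $\Lambda\backslash\Hs$.
\end{enumerate}

\begin{lemma}\label{approx}
The critical exponent of a non-elementary Kleinian group $\Lambda$ is the supremum of the critical exponents of its convex cocompact subgroups.
\end{lemma}

\begin{proof}
By (1) and (2) we may assume that $\Lambda$ is finitely generated and has a descending chain of normal subgroups $D_i$, with trivial intersection and with each $\Lambda/D_i$ torsion-free nilpotent. The manifold $\Lambda\backslash\Hs$ has finitely many cusps and finitely many degenerate ends.

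If $P$ is a cusp subgroup, the groups $P\cap D_i$ form a descending chain of direct summands of $P$, so they are eventually trivial. Hence for large $i$ the group $D=D_i$ has no parabolic elements and contains none of the groups carried by the degenerate ends. We may also assume that $\Lambda/D$ is non-abelian, and hence not virtually cyclic.

As $\Lambda/D$ is torsion-free, $D$ contains no finite index subgroup of a group carried by a degenerate end. As $\Lambda/D$ is not virtually cyclic, $D$ contains no virtual fiber. By (3), every finitely generated subgroup of $D$ is geometrically finite without parabolics, that is, convex cocompact. By (1), the supremum of their exponents is $\delta(D)=\delta(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{far}]
We may assume $\epsilon<1$. Take $x_n$ from Lemma~\ref{local}, and let $\Gamma_n$ be a conjugate of $\Gamma$ for which $o$ projects to $x_n$. Since $\inj(x_n)\ge\mu/2$, a subsequence converges geometrically to a Kleinian group $\Lambda$. The pointed manifolds $(M,x_n)$ then converge smoothly on compact sets to $\Lambda\backslash\Hs$. The functions $h_n$ are supported in balls of fixed radius, so $\lambda_0(\Lambda\backslash\Hs)\le\epsilon$. By \eqref{EPS},
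\[
\delta(\Lambda)\ge1+\sqrt{1-\epsilon}>2-\epsilon .
\]
Lemma~\ref{approx} gives a convex cocompact subgroup $H<\Lambda$ with $\delta(H)>2-\epsilon$.

Approximate a finite generating set of $H$ by elements of $\Gamma_n$. The group $H$ is finitely presented and the $\Gamma_n$ are uniformly discrete, so for large $n$ this defines homomorphisms $\iota_n:H\to\Gamma_n$ converging to the inclusion.

We now use the stability of convex cocompact groups \cite{Marden}. For large $n$ the $\iota_n$ are faithful and convex cocompact, their orbit maps at $o$ are quasi-isometric embeddings with uniform constants, and they are induced by quasiconformal maps with dilatation tending to $1$. It follows that $\delta(\iota_nH)\to\delta(H)$, and that the convex hull of the limit set of $\iota_nH$ lies within a fixed distance $R'$ of $\iota_n(H)o$. The corresponding subgroup of $\Gamma$ has its core in $B(x_n,R')$, which misses $K$ for large $n$.
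\end{proof}

\section{Dehn filling and Cannon--Thurston maps}\label{filling}

\subsection{Transverse languages}
Let $G$ be a group with a finite symmetric generating set $S$. We use the same alphabet $S$ for all quotients of $G$. Write $|g|_G$ for word length and $B_R$ for the ball of radius $R$ about the identity.

\begin{dfn}
Two subsets $Y,Z\subset G$ are \emph{transverse} if $Y\cap B_RZB_R$ is finite for every $R$.

A \emph{language} is a set of words in $S$ closed under taking subwords and formal inverses. A language $\cL$ is \emph{quasi-geodesic in $G$} if, for some $C$, every $w\in\cL$ has length at most $C|w|_G+C$. When speaking of transversality, we identify a language with its image in $G$.
\end{dfn}

Transversality is symmetric, and it persists when $Z$ is replaced by a subset of some $B_RZB_R$. Neither notion changes if another finite generating set is used to define the word metric.

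\subsection{Cusped spaces}
Suppose that $G$ is hyperbolic relative to a finite family $\cP$ of subgroups. Enlarge the generating set so that it contains generators of each $P\in\cP$. The \emph{cusped space} $X$ is obtained from the Cayley graph by attaching a combinatorial horoball to every coset of every $P\in\cP$ \cite{GM08}. It is a locally finite hyperbolic graph on which $G$ acts properly. The \emph{depth} of a vertex is its distance to $G$. Fix a compatible metric on the compact space $\overline G=G\cup\partial X$.

Gerasimov \cite{Gerasimov} proved that $\overline G$ is a quotient of a Floyd compactification of $G$. With Karlsson's lemma \cite{Karlsson} this gives:

\begin{thm}\label{floyd}
For all $C,\epsilon>0$ there is $D$ such that the vertex set of any $C$-quasi-geodesic path in the Cayley graph which avoids $B_D$ has diameter less than $\epsilon$ in $\overline G$.
\end{thm}

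\begin{lemma}\label{cusped}
\begin{enumerate}
\item For every $C$ there is $R_0$ with the following property. If a geodesic of $X$ joins the endpoints of a $C$-quasi-geodesic path in the Cayley graph, then each of its vertices of depth zero is within word distance $R_0$ of that path.
\item If $\cL$ is quasi-geodesic in $G$ and transverse to every $P\in\cP$, then the paths labelled by $\cL$ are uniform quasi-geodesics in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise, after translating, there are $C$-quasi-geodesics avoiding $B_n$ whose endpoints are joined by geodesics of $X$ through $1$. By Theorem~\ref{floyd}, along a subsequence both endpoints converge to the same point of $\partial X$. This is impossible, since their Gromov product at $1$ is zero.

(2) Let $w\in\cL$, and let $x,y$ be consecutive vertices of depth zero on a geodesic of $X$ from $1$ to $w$. Either $x^{-1}y$ is a generator or it lies in some $P\in\cP$. In the second case it lies, by (1), in the finite set $P\cap B_{R_0}\cL B_{R_0}$. Hence $|w|_G$ is at most a constant times $d_X(1,w)$.
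\end{proof}

\subsection{Dehn filling}
By a \emph{filling} of $(G,\cP)$ we mean the quotient of $G$ by the normal closure of finite index normal subgroups $N_P\lhd P$, $P\in\cP$. A sequence of fillings $\pi_n:G\to G_n$ is \emph{long} if each non-trivial element of each $P$ lies in $N_P$ for only finitely many $n$. Put $X_n=\ker(\pi_n)\backslash X$.

\begin{thm}[\cite{Osin07,GM08,AGM}]\label{dehn}
Let $\pi_n:G\to G_n$ be a long sequence of fillings. Every finite subset of $G$ is mapped injectively for all large $n$. Moreover, for all large $n$ the group $G_n$ is hyperbolic, and $X_n$ is hyperbolic with a constant independent of $n$.
\end{thm}

In particular, for each $r$, balls of radius $r$ in $X$ centered at elements of $G$ embed isometrically in $X_n$ for large $n$.

The \emph{height} of $H<G$ is the largest $k$ for which there are $k$ distinct cosets $g_iH$ with $\bigcap_i g_iHg_i^{-1}$ infinite. It is finite for quasiconvex subgroups of hyperbolic groups, and it is zero exactly when $H$ is finite.

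The next theorem is the inductive step in the proof of \cite[Theorem A.1]{Agol13}, and rests on Wise's Malnormal Special Quotient Theorem \cite{Wise}. Part (3) is the uniform relative quasiconvexity of \cite[\S4]{AGM}; see also \cite{GM21}.

\begin{thm}[Agol--Groves--Manning]\label{agm}
Let $G$ be hyperbolic, and let $H<G$ be a quasiconvex, virtually compact special subgroup of infinite index and of height $k\ge1$. Then $G$ is hyperbolic relative to a finite family $\cP$, each member of which has a finite index subgroup conjugate into $H$, and there is a long sequence of fillings $\pi_n:G\to G_n$ such that:
\begin{enumerate}
\item $\pi_n(H)$ is quasiconvex, virtually compact special, and of height less than $k$;
\item if $g\notin H$, then $\pi_n(g)\notin\pi_n(H)$ for all large $n$;
\item for every $r$ there is $\lambda$, independent of $n$, such that every point of depth at most $r$ on a geodesic of $X_n$ between two elements of $\pi_n(H)$ is within $\lambda$ of $\pi_n(H)$.
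\end{enumerate}
\end{thm}

Let $\cL$ be quasi-geodesic in $G$. We say that a quotient $G\to G'$ \emph{respects} $\cL$ if $\cL$ is quasi-geodesic in $G'$, and any two sublanguages of $\cL$ which are transverse in $G$ remain transverse in $G'$. This property is preserved under composition. In the next lemma, a single filling handles all pairs of sublanguages at once.

\begin{lemma}\label{respect}
Let $\pi_n:G\to G_n$ be a long sequence of fillings of $(G,\cP)$. Let $\cL$ be quasi-geodesic in $G$ and transverse to every $P\in\cP$.
\begin{enumerate}
\item For all large $n$, the quotient $\pi_n$ respects $\cL$.
\item If $H$ and $\pi_n$ are as in Theorem~\ref{agm}, and $\cL$ is transverse to $H$, then for all large $n$ the language $\cL$ is transverse to $\pi_n(H)$ in $G_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{cusped}, paths labelled by $\cL$ are uniform quasi-geodesics in $X$. By Theorem~\ref{dehn} and the local-to-global principle, for large $n$ they are quasi-geodesics in $X_n$, with constants independent of $n$. In particular $\cL$ is quasi-geodesic in $G_n$.

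The Morse lemma and thinness of quadrilaterals now give a constant $R_1$, independent of $n$, with the following property.
\begin{itemize}
\item[$(*)$] Let $u$ be a path in $X_n$ labelled by $\cL$. Let $v$ be either another such path or a geodesic, and suppose that the endpoints of $v$ are within $R$ of those of $u$. Then $u$ lies within $R_1$ of $v$, apart from initial and terminal segments whose lengths are bounded in terms of $R$.
\end{itemize}

(1) Suppose that sublanguages $\cA,\cB\subset\cL$ are not transverse in $G_n$. By $(*)$, for every $m$ there is a path $u_0,\dots,u_m$ in $G_n$, with label $s_1\cdots s_m\in\cA$, whose vertices are within $R_1$ of vertices $v_0,\dots,v_m$ of one path $v$ labelled by $\cB$.

Let $\Phi=\{a\in G:d_X(1,a)\le R_1\}$, a finite set. Choose $a_i\in\Phi$ with $\pi_n(a_i)=u_i^{-1}v_i$. Let $w_i$ be the word read along $v$, forwards or backwards, from $v_{i-1}$ to $v_i$. Its length is bounded independently of $n$, $m$, $\cA$ and $\cB$. The relations
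\[
a_{i-1}w_i=s_ia_i
\]
hold in $G_n$, and both sides range over a fixed finite subset of $G$. So they hold in $G$ once $n$ exceeds a threshold which does not depend on $m$, $\cA$ or $\cB$. Multiplying them gives
\[
s_1\cdots s_m=a_0\,(w_1\cdots w_m)\,a_m^{-1}\quad\text{in }G .
\]
The word $w_1\cdots w_m$ is freely equal to the word read along $v$ from $v_0$ to $v_m$, which belongs to $\cB$. Since $m$ is arbitrary and $\cA$ is quasi-geodesic, $\cA$ and $\cB$ are not transverse in $G$.

(2) Take $\lambda$ from Theorem~\ref{agm}(3) with $r=R_1$, and put
\[
\Psi=\{a\in G:d_X(1,a)\le R_1+\lambda\}.
\]
This set is finite and symmetric. By hypothesis there is $m$ such that no word of $\cL$ of length $m$ represents an element of $\Psi H\Psi$. Apply Theorem~\ref{agm}(2) to the finitely many elements $awb$, where $a,b\in\Psi$ and $w\in\cL$ has length $m$. We find that, for large $n$, no such $w$ represents an element of $\pi_n(\Psi H\Psi)$.

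If $\cL$ were not transverse to $\pi_n(H)$, then $(*)$ would give a path of length $m$, labelled by $\cL$, lying within $R_1$ of a geodesic between two elements of $\pi_n(H)$. Its endpoints would be within $R_1+\lambda$ of $\pi_n(H)$. Its label would then represent an element of $\pi_n(\Psi H\Psi)$, a contradiction.
\end{proof}

\begin{prop}\label{finite}
Let $G$ be hyperbolic, and let $H<G$ be quasiconvex and virtually compact special. Let $\cL$ be an infinite language which is quasi-geodesic in $G$ and transverse to $H$. Then $G$ has a hyperbolic quotient which respects $\cL$ and in which $H$ has finite image.
\end{prop}

\begin{proof}
We use induction on the height of $H$. If $H$ is finite there is nothing to prove. Otherwise, $H$ has infinite index because it is transverse to an infinite set, and Theorem~\ref{agm} applies. Each $P\in\cP$ is contained in some $B_RHB_R$, so it is transverse to $\cL$. By Lemma~\ref{respect}, for large $n$ the hyperbolic quotient $G_n$ respects $\cL$, and $\cL$ is transverse to $\pi_n(H)$. By Theorem~\ref{agm}(1), the inductive hypothesis applies to $\pi_n(H)<G_n$.
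\end{proof}

\subsection{The language of a convex cocompact subgroup}
Now let $\Gamma$ be a finitely generated Kleinian group, with a fixed finite symmetric generating set. The first part of the next lemma is a case of the principle that stability pulls back under proper actions \cite{ADT}. We include the short argument.

\begin{lemma}\label{lines}
Let $H<\Gamma$ be non-elementary and convex cocompact.
\begin{enumerate}
\item For every $R$ there is $R'$ such that any geodesic in the Cayley graph of $\Gamma$ with endpoints within $R$ of $H$ lies within $R'$ of $H$.
\item There is $R_H$ such that, for every $h\in H$, some bi-infinite geodesic in the Cayley graph lies within $R_H$ of $H$ and passes within $R_H$ of both $1$ and $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Y$ be the convex hull of the limit set of $H$. For each $D$, the elements $\gamma$ with $d(\gamma o,Y)\le D$ are at bounded word distance from $H$. Take $D$ large enough that the endpoints of the geodesic satisfy this inequality. Consider a subsegment, of length $\ell$, between two consecutive vertices which satisfy it. Outside the $D$-neighborhood of $Y$, projection to $Y$ contracts lengths by a factor $O(e^{-D})$. Since the orbit map of $H$ is a quasi-isometric embedding,
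\[
\ell\le Ce^{-D}\ell+C_D ,
\]
where $C$ does not depend on $D$. For large $D$ this bounds $\ell$, proving (1).

(2) Any two points of $Y$ lie uniformly close to a single geodesic with both endpoints in the limit set. So there is such a geodesic passing uniformly close to $o$ and $ho$. Choose $h_n^\pm\in H$ with $h_n^\pm o$ tending to its endpoints. By (1), word geodesics from $h_n^-$ to $h_n^+$ stay uniformly close to $H$, so they map to uniform quasi-geodesics in $\Hs$. For large $n$ they therefore pass uniformly close to $1$ and to $h$. Take a subsequential limit.
\end{proof}

An \emph{$H$-line} is a left translate of a bi-infinite geodesic lying within $R_H$ of $H$. Let $\cL(H)$ be the language of labels of finite subpaths of $H$-lines. Its words are geodesic in $\Gamma$, and with $R=R_H$ we have
\begin{equation}\label{same}
H\subset B_R\,\cL(H)\,B_R,\qquad \cL(H)\subset B_RHB_R .
\end{equation}
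The orbit map sends an $H$-line to a quasi-geodesic of $\Hs$. The hyperbolic geodesic with the same endpoints projects into $C(H)$.

\subsection{Cannon--Thurston maps}
By Thurston's hyperbolization theorem for pared manifolds, $\Gamma$ is hyperbolic relative to its cusp subgroups. Cyclic peripheral subgroups may be discarded, so it is also hyperbolic relative to the cusp subgroups of rank two alone. Let $X$ and $\overline\Gamma=\Gamma\cup\partial X$ be formed using all the cusp subgroups.

\begin{thm}[Mj \cite{Mj14,Mj17}]\label{CT}
The orbit map extends to a continuous map $\kappa:\overline\Gamma\to\Hs\cup\partial\Hs$. The fixed point in $\partial\Hs$ of a rank two cusp subgroup has exactly one preimage.
\end{thm}

The second assertion is a special case of the description of the fibers of $\kappa$ in \cite{Mj17}. The only points identified with other points are endpoints of leaves of the ending laminations, which are not parabolic points, and fixed points of the adjacent rank one cusps. We need this assertion only when $\Gamma$ has rank two cusps.

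\begin{lemma}\label{transverse}
Let $H_0,H_1,\dots$ be as in Theorem~\ref{kill}, and put $\cL_j=\cL(H_j)$.
\begin{enumerate}
\item For every $k$, the language $\bigcup_{j\ne k}\cL_j$ is transverse to $H_k$.
\item The language $\bigcup_j\cL_j$ is transverse to every rank two cusp subgroup.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{floyd}, a bi-infinite geodesic $\sigma:\Z\to\Gamma$ has endpoints $\sigma^\pm\in\partial X$. The same theorem shows that if such geodesics $\sigma_n$ converge pointwise to $\sigma$, then $\sigma_n^\pm\to\sigma^\pm$.

(1) Suppose not. Then there are $R$ and $H_{j_n}$-lines $\sigma_n$, with $j_n\ne k$, which have arbitrarily long segments with endpoints within $R$ of $H_k$. By Lemma~\ref{lines}(1), these segments lie within some $R'$ of $H_k$. Translate by $H_k$ and reparametrize, so that the midpoints of the segments are $\sigma_n(0)\in B_{R'}$.

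A subsequence converges to a geodesic $\sigma$ lying within $R'$ of $H_k$. Thus $\kappa(\sigma^\pm)$ are distinct points of the limit set of $H_k$. Since $\kappa$ is continuous, the hyperbolic geodesics joining $\kappa(\sigma_n^\pm)$ converge to the one joining $\kappa(\sigma^\pm)$. The former project into $C(H_{j_n})$ and the latter into $C(H_k)$. This contradicts $d(C(H_{j_n}),C(H_k))\ge1$.

(2) Let $P$ be a rank two cusp subgroup, with fixed points $\hat p\in\partial X$ and $p=\kappa(\hat p)$. Let $R_0$ be the constant of Lemma~\ref{cusped}(1) for geodesics. If the claim fails, there are $R\ge R_0$, $H_{j_n}$-lines $\sigma_n$, and times $t_n\to\infty$, such that $\sigma_n(0)$ and $\sigma_n(t_n)$ are within $R$ of $P$.

The point $\kappa(\sigma_n^-)$ is a conical limit point, so it is not $p$. Hence $\sigma_n$ has a first vertex within $R$ of $P$. After reparametrizing and translating by $P$, we may assume that this vertex is $\sigma_n(0)\in B_R$. Pass to a subsequence with $\sigma_n\to\sigma$. Then $\sigma(-t)$ is at distance greater than $R$ from $P$ for all $t>0$.

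We claim that $\sigma^-\ne\hat p$. Otherwise, geodesics of $X$ from $\sigma(0)$ to $\sigma(-t)$ would go arbitrarily deep into the horoball of $P$. They would then contain vertices of $P$ arbitrarily far from $\sigma(0)$. By Lemma~\ref{cusped}(1), these vertices would be within $R_0$ of vertices $\sigma(-t')$ with $t'>0$, which is impossible. Theorem~\ref{CT} now gives $\kappa(\sigma^-)\ne p$.

On the other hand $\sigma_n(t_n)\to\hat p$, and so $\sigma_n^+\to\hat p$ by Theorem~\ref{floyd}. The hyperbolic geodesics joining $\kappa(\sigma_n^\pm)$ therefore converge to a geodesic ending at $p$. For large $n$ they enter any prescribed horoball at $p$. This contradicts the assumption that the sets $C(H_j)$ avoid a fixed neighborhood of the cusp.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kill}]
For $k\ge0$ put
\[
\cK_k=\cL_0\cup\bigcup_{j>k}\cL_j .
\]
We construct successive hyperbolic quotients $\Gamma\to Q_0\to Q_1\to\cdots$ such that:
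\begin{enumerate}
\item[(a)] $H_1,\dots,H_k$ have finite images in $Q_k$;
\item[(b)] $\cK_k$ is quasi-geodesic in $Q_k$;
\item[(c)] for every $j>k$, the languages $\cK_j$ and $\cL_j$ are transverse in $Q_k$.
\end{enumerate}

For $k=0$, conditions (b) and (c) hold in $\Gamma$ itself. Indeed, all words of $\cK_0$ are geodesic, and (c) follows from Lemma~\ref{transverse}(1) and \eqref{same}. If $\Gamma$ has no rank two cusps it is hyperbolic, and we put $Q_0=\Gamma$. Otherwise, take a long sequence of fillings along the rank two cusp subgroups, which exists because $\Z^2$ is residually finite. By Theorem~\ref{dehn} and Lemmas~\ref{transverse}(2) and~\ref{respect}(1), a late term $Q_0$ is hyperbolic and respects $\cK_0$. Thus (b) and (c) hold in $Q_0$.

Suppose that $Q_k$ has been constructed. A convex cocompact subgroup is undistorted in $\Gamma$. So by (b) and \eqref{same}, both $H_0$ and $H_{k+1}$ map to $Q_k$ by quasi-isometric embeddings. These groups are torsion-free, so the maps are injective. The image of $H_{k+1}$ is therefore quasiconvex and virtually compact special. By (c) and \eqref{same}, it is transverse to $\cK_{k+1}$.

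Proposition~\ref{finite} gives a hyperbolic quotient $Q_{k+1}$ of $Q_k$ which respects $\cK_{k+1}$, and in which $H_{k+1}$ has finite image. For $j>k+1$, both $\cK_j$ and $\cL_j$ are sublanguages of $\cK_{k+1}$. Hence (a)--(c) hold for $k+1$.

Let $N$ be the union of the increasing sequence of kernels of the maps $\Gamma\to Q_k$. By (a), it contains a finite index subgroup of each $H_j$ with $j\ge1$. We have seen that $H_0$ injects into every $Q_k$, so $N\cap H_0=\{1\}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofs}

\begin{mainagain}
Let $\Gamma$ be a finitely generated geometrically infinite Kleinian group, and let $F<\Gamma$ be any non-elementary convex cocompact subgroup. Then there is a normal subgroup $N\lhd\Gamma$ with $\delta(N)=2$ and $N\cap F=\{1\}$.
\end{mainagain}

\begin{proof}
Put $H_0=F$. Choose disjoint closed standard neighborhoods of the rank two cusps of $M$ which miss $C(H_0)$, and let $V$ be their union. Its boundary is a finite union of tori, hence compact.

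Using Theorem~\ref{far}, choose non-elementary convex cocompact subgroups $H_1,H_2,\dots$ in turn, so that $\delta(H_j)>2-1/j$ and $C(H_j)$ avoids both $\partial V$ and the closed $1$-neighborhood of $C(H_0)\cup\dots\cup C(H_{j-1})$. Each $C(H_j)$ is connected and contains a closed geodesic, so it lies outside $V$.

Theorem~\ref{kill} now gives $N\lhd\Gamma$ with $N\cap F=\{1\}$ and with $N\cap H_j$ of finite index in $H_j$ for all $j\ge1$. Therefore
\[
2\ge\delta(N)\ge\delta(N\cap H_j)=\delta(H_j)>2-1/j
\]
for every $j\ge1$, and $\delta(N)=2$.
\end{proof}

It remains to deduce the two corollaries.

\begin{proof}[Proof of Corollary~\ref{iff}]
The main theorem of \cite{CDST} states that a subgroup of a strongly positively recurrent group has the same critical exponent as the group if and only if it is co-amenable. Non-elementary geometrically finite Kleinian groups are strongly positively recurrent, so they satisfy Brooks' criterion.

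If $\Gamma$ is geometrically infinite, apply Theorem~\ref{main} to a Schottky subgroup $F$ of rank two. Then $\delta(N)=2=\delta(\Gamma)$, while $\Gamma/N$ contains a copy of $F$ and is not amenable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fiber}]
The fiber group $\Gamma$ is geometrically infinite, so we may take $N$ as in the previous proof. Then $\delta(N)=2=\delta(\Delta)$, and $N$ is co-amenable in the cocompact group $\Delta$ by \cite{CDST}. The averaging operator of $S$ on $\ell^2(\Delta/N)$ therefore has norm $1$.

The $\Gamma$-orbits in $\Delta/N$ are the sets $t^n\Gamma/N$, for $n\in\Z$. On $t^n\Gamma/N$, an element $\gamma\in\Gamma$ acts as $t^{-n}\gamma t^n$ acts on $\Gamma/N$. The norm of the averaging operator is thus the supremum over $n$ of the spectral radii of $\Gamma/N$ with respect to $t^{-n}St^n$, and this supremum equals $1$.
\end{proof}

\end{document}
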